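\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Ratio limit theorems for infinite covers]{Ratio limit theorems for infinite covers in negative curvature and in higher rank}
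\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a regular cover of a closed negatively curved manifold, other than the universal cover, and let $N(R)$ count the geodesic arcs of length at most $R$ between two points of $M$. We prove that $N(R+t)/N(R)\to e^{\delta t}$, where $\delta$ is the critical exponent. The same law holds for the closed geodesics of the base that split in $M$. The deck group is arbitrary.

In higher rank, we prove a ratio limit theorem in every interior direction for infinite normal subgroups of Zariski dense Anosov groups. We also show that their growth indicators are $C^1$ and vertically tangent. This gives an entropy rigidity theorem with no divergence hypothesis. The results on orbits hold more generally for confined subgroups. The proof counts paths in a graph of surgeries, and uses neither mixing nor spectral theory.
\end{abstract}

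\maketitle
\tableofcontents

\section{Introduction}

One of the first things to ask about a discrete group of isometries is how its orbits grow. We are concerned here with the regularity of this growth for fundamental groups of \emph{infinite covers}.

Let $M_0=\Ga_0\backslash X$ be a closed Riemannian manifold of negative curvature, with universal cover $X$. Let $M=\Ga\backslash X$ be the cover given by a non-elementary subgroup $\Ga<\Ga_0$. For $p,q\in X$, set
$$
N(R):=\#\{\ga\in\Ga: d(p,\ga q)\le R\}.
$$
Roblin showed that $\frac1R\log N(R)$ converges \cite{Ro02}. Its limit is the critical exponent $\delta>0$ of $\Ga$.

When $M$ is compact, Margulis proved that $N(R)\sim Ce^{\delta R}$ \cite{Ma}. Roblin extended this to groups with non-arithmetic length spectrum and finite Bowen--Margulis--Sullivan measure \cite{Ro03}. That measure is infinite for an infinite regular cover, and Roblin's theorem then gives only $N(R)=o(e^{\delta R})$.

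\subsection{Earlier work on covers and Problems}

Finer results have depended on the harmonic analysis of the deck group. For abelian covers, asymptotics for $N(R)$ are due to Pollicott--Sharp \cite{PoS}, and closed geodesics were counted by Phillips--Sarnak \cite{PhS} and Katsuda--Sunada \cite{KS}, among others. Katsuda treats nilpotent covers of hyperbolic surfaces \cite{Ka}. For general deck groups, the literature concentrates on the exponent $\delta$; see for instance \cite{DS}.

An explicit asymptotic formula valid for all deck groups is not to be expected. One can still ask whether the subexponential factor oscillates. For normal subgroups of a free group with its standard word metric, Szwarc proved a ratio limit theorem by spectral methods \cite{Sz}. Ratio limits for certain group extensions of Gibbs--Markov maps are studied in \cite{GT}. As far as we know, the Riemannian problem has remained open.

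\begin{problem}\label{prob:one}
Does $N(R+t)/N(R)$ converge to $e^{\delta t}$ for every non-trivial normal subgroup $\Ga\lhd\Ga_0$? Does the same hold for closed geodesics?
\end{problem}

In higher rank, the distance is replaced by the Cartan projection, and $\delta$ by Quint's growth indicator $\psi_\Ga$. For a general Zariski dense discrete group, this function is concave \cite{Qu}. For an Anosov group it is also analytic in the interior of the limit cone and vertically tangent along the boundary (\cite{Sa14}, \cite{PS}, \cite{Sa24}, \cite{KOW}). These properties come from the thermodynamic formalism of a flow on a compact space, which is not available for a normal subgroup of infinite index. See \cite{GM} for Patterson--Sullivan theory on nilpotent covers in this setting.

\begin{problem}\label{prob:two}
Let $\Ga$ be an infinite normal subgroup of a Zariski dense Anosov group. Is $\psi_\Ga$ differentiable and vertically tangent? Does its derivative govern the local distribution of Cartan projections?
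\end{problem}

We answer both problems affirmatively.

\subsection{Main results in negative curvature}

A regular cover of $M_0$ other than $X$ has injectivity radius bounded from above. For orbit counting, this is the only property that we need.

\begin{theorem}\label{thm:arcs}
Let $M$ be a cover of a closed negatively curved manifold, and suppose that the injectivity radius of $M$ is bounded from above. Then for all $p,q\in X$ and $t\in\R$,
$$
\lim_{R\to+\infty}\frac{N(R+t)}{N(R)}=e^{\delta t}.
$$
\end{theorem}

Equivalently, $N(R)=e^{\delta R}L(e^R)$ with $L$ slowly varying.

For a regular cover, let $\pi(T)$ be the number of primitive oriented closed geodesics of $M_0$ of length at most $T$ whose conjugacy class lies in $\Ga$. These are the geodesics that split completely in $M$.

\begin{theorem}\label{thm:closed}
Let $\Ga\lhd\Ga_0$ be any non-trivial normal subgroup. Then for all $t\in\R$,
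$$
\lim_{T\to+\infty}\frac{\pi(T+t)}{\pi(T)}=e^{\delta t}.
$$
Moreover, $\pi(T)\asymp N(T)/T$ for large $T$.
\end{theorem}

\subsection{Subgroups of Anosov groups}

The bound on the injectivity radius has an algebraic form. We call a subgroup $\Ga$ of a countable group $\Ga_0$ \emph{confined} if no sequence of $\Ga_0$-conjugates of $\Ga$ converges in $\{0,1\}^{\Ga_0}$ to a finite subgroup. Infinite normal subgroups are confined, and so are the subgroups containing them.

Let $\Gsf$ be a connected semisimple real algebraic group, and let $\theta$ be a non-empty set of simple roots that is invariant under the opposition involution. Write $\kappa:\Gsf\to\fa_\theta$ for the partial Cartan projection (see Section \ref{subsec:examples}). For $\Ga<\Gsf$, let $\Lc_\Ga\subset\fa_\theta$ be the asymptotic cone of $\kappa(\Ga)$. The growth indicator $\psi_\Ga(v)$ is the exponential growth rate of $\kappa(\Ga)$ in the direction $v$ (see Section \ref{sec:growth}). A linear form $\psi$ is \emph{tangent} to $\psi_\Ga$ at $v$ if $\psi\ge\psi_\Ga$ and $\psi(v)=\psi_\Ga(v)$.

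\begin{theorem}\label{thm:anosov}
Let $\Ga_0<\Gsf$ be a Zariski dense $\theta$-Anosov subgroup, and let $\Ga<\Ga_0$ be confined.
\begin{enumerate}
\item The cone $\Lc_\Ga$ has non-empty interior, on which $\psi_\Ga$ is $C^1$. No linear form is tangent to $\psi_\Ga$ at a non-zero point of $\partial\Lc_\Ga$.
\item Let $v\in\inte\Lc_\Ga$ be a unit vector, and let $\psi$ be the derivative of $\psi_\Ga$ at $v$. Let $A,B$ be bounded Borel sets with Lebesgue-null boundaries, with $B$ of positive measure. As $x\to\infty$ with $x/\norm{x}\to v$,
$$
\frac{\#\{\ga\in\Ga:\kappa(\ga)\in x+A\}}{\#\{\ga\in\Ga:\kappa(\ga)\in x+B\}}
\longrightarrow\frac{\int_Ae^{\psi(u)}\,du}{\int_Be^{\psi(u)}\,du}.
$$
\item Let $N(R)=\#\{\ga\in\Ga:\norm{\kappa(\ga)}\le R\}$, and let $\delta$ be its exponential growth rate. Then $N(R+t)/N(R)\to e^{\delta t}$ for every $t\in\R$.
\end{enumerate}
\end{theorem}

For Borel Anosov groups, (3) concerns Riemannian balls in the symmetric space.

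Part (1) has a consequence for rigidity. For a linear form $\psi$ that is positive on $\Lc_\Ga\smallsetminus\{0\}$, let $\delta_\psi(\Ga)$ be the abscissa of convergence of $\sum_{\ga\in\Ga}e^{-s\psi(\kappa(\ga))}$.

\begin{corollary}\label{cor:rigidity}
In the setting of Theorem \ref{thm:anosov}, let $\psi_1\neq\psi_2$ be two such forms with $\delta_{\psi_1}(\Ga)=\delta_{\psi_2}(\Ga)=1$. Then
$$
\delta_{t\psi_1+(1-t)\psi_2}(\Ga)<1\quad\text{for all }0<t<1.
$$
\end{corollary}

Canary--Zhang--Zimmer proved this inequality for Zariski dense transverse groups when the Poincar\'e series of the intermediate form diverges at its exponent \cite{CZZ}. We make no such assumption.

For example, take two distinct points of the Teichm\"uller space of a closed surface, with displacement functions $d_1$ and $d_2$. Let $\delta_1,\delta_2$ be the two critical exponents of a non-trivial normal subgroup. Then the exponent of $d_1+d_2$ on this subgroup is strictly less than $\delta_1\delta_2/(\delta_1+\delta_2)$. For the whole surface group, this is the theorem of Bishop--Steger \cite{BS}; see also Burger \cite{Bu}.

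\subsection{The general statement}

Both settings fit into one framework. A map $\kappa$ from a hyperbolic group to a Euclidean space $\fa$ is a \emph{Cartan map} if its Gromov product extends continuously to the boundary, it grows linearly, and its cross-ratios generate a dense subgroup (Definition \ref{def:cartan}).

\begin{theorem}\label{thm:general}
Let $\Ga_0$ be a non-elementary hyperbolic group, $\kappa:\Ga_0\to\fa$ a Cartan map, and $\Ga<\Ga_0$ a confined subgroup. Then conclusions (1)--(3) of Theorem \ref{thm:anosov} hold.
\end{theorem}

\begin{remark}
We do not identify the slowly varying factor $L$, and we do not prove that $\psi_\Ga$ is strictly concave. Covers with unbounded injectivity radius are not treated.
\end{remark}

\subsection{On the proof}

Cut an element $\ga\in\Ga$ along a geodesic as $\ga=gh$, and replace it by
$$
g\varphi h=(g\varphi g^{-1})\ga,\qquad\text{where } g\varphi g^{-1}\in\Ga .
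$$
The resulting change in $\kappa$ is determined, up to a small error, by $\varphi$ and by the shape of the geodesic near the cut. Choi--Kim use this surgery on limit points to prove quasi-invariance of horospherical Radon measures, and also to force a prescribed pattern along almost every ray \cite[Section 6]{CK}. Earlier results of this kind for covers are due to Ledrappier--Sarig \cite{LS} and Landesberg--Lindenstrauss \cite{LL}.

Such measure rigidity does not settle Problem \ref{prob:one}. An infinite cover can carry horospherical measures with many scaling exponents, and one must exclude that a wrong exponent appears along a sparse sequence of radii.

We follow the scheme of Kesten's ratio theorem for self-avoiding walks \cite{Ke}: a pattern theorem, and then an exchange of patterns. In our setting, patterns in a geodesic are only defined coarsely, and each exchange has an error. We therefore count sites with Lipschitz weights, and regard the surgeries as the edges of a weighted directed graph on $\Ga$.

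The degrees in this graph change by a bounded amount along each edge. An excess of out-degree over in-degree that is linear in $|\ga|$ thus persists for linearly many steps. If too many elements had such an excess, $\Ga$ would grow faster than $\psi_\Ga$ permits. This one estimate (Lemma \ref{lem:expansion}) gives both the pattern theorem and the exchange ratio. The ratio determines the tangent form, which proves differentiability.

\subsection{Organization}
Section \ref{sec:hyp} collects facts on hyperbolic groups and confined subgroups. Cartan maps are introduced in Section \ref{sec:cartan}. Section \ref{sec:growth} gives counting bounds on the exponential scale. The surgery graphs are studied in Section \ref{sec:surgery}, and the main results are proved in Section \ref{sec:ratio}.

\subsection{Notation}
The letters $c$ and $C$ denote positive constants that may change from line to line. We write $a\asymp b$ if $a/b$ lies between two positive constants.

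\section{Geometry of hyperbolic groups}\label{sec:hyp}

Let $\Ga_0$ be a non-elementary hyperbolic group, with word length $|\cdot|$ and Gromov product $(p|q)=\frac12(|p|+|q|-|p^{-1}q|)$.

\subsection{The compactification}
Set
$$
Z:=\Ga_0\cup\partial\Ga_0,\qquad
\Omega:=(Z\times Z)\smallsetminus\{(\xi,\xi):\xi\in\partial\Ga_0\}.
$$
A \emph{boundary pair} is a point of $\Omega$ with both coordinates in $\partial\Ga_0$. We use the following standard facts; see \cite{CDP}.
\begin{enumerate}
\item[(H1)] A subset of $\Ga_0\times\Ga_0$ is relatively compact in $\Omega$ if and only if the Gromov product is bounded on it. Up to a bounded error, $(p|q)$ is the distance from $e$ to a geodesic $[p,q]$.
\item[(H2)] If $g_n\to\xi$ and $g_n^{-1}\to\eta$ with $\xi,\eta\in\partial\Ga_0$, then $g_nz\to\xi$ locally uniformly for $z\in Z\smallsetminus\{\eta\}$.
\item[(H3)] There is a compatible metric $\varrho$ on $Z$ such that $\varrho(p,q)\le Ce^{-c(p|q)}$ for $p,q\in\Ga_0$, and each element of $\Ga_0$ acts by a Lipschitz map.
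\end{enumerate}
For (H3), give the edges of the Cayley graph at distance $n$ from $e$ the length $e^{-cn}$, with $c$ small.

We call a subgroup $H<\Ga_0$ \emph{full} if its limit set is $\partial\Ga_0$. The pairs of fixed points of its infinite order elements are then dense in $\partial\Ga_0\times\partial\Ga_0$. Hence for any $\xi,\eta\in\partial\Ga_0$ there are $b_n\in H$ with $b_n\to\xi$ and $b_n^{-1}\to\eta$. By (H2), each $H$-orbit in $Z$ accumulates at every point of $\partial\Ga_0$.

\subsection{Confined subgroups}
For $\Ga<\Ga_0$, let $\Hc\subset\{0,1\}^{\Ga_0}$ be the closure of the set of conjugates of $\Ga$. It is a compact, totally disconnected space of subgroups, on which $\Ga_0$ acts continuously by conjugation.

\begin{lemma}\label{lem:full}
If $\Ga$ is confined, then every $H\in\Hc$ is full.
\end{lemma}

\begin{proof}
Suppose that $\xi\in\partial\Ga_0$ is not in the limit set of $H$. Let $U\subset Z$ be a compact neighborhood of $\xi$ that misses this limit set. By (H2), the set $S=\{h\in H:hU\cap U\ne\emptyset\}$ is finite.

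Choose $g_n\to\xi$ such that $g_n^{-1}Hg_n$ converges to some $H'\in\Hc$. Let $a\in H'$. For large $n$, the element $g_nag_n^{-1}$ lies in $H$ and sends $g_n\in U$ to $g_na\in U$, so it lies in $S$. Thus $\#H'\le\#S$, which contradicts confinement.
\end{proof}

\section{Cartan maps}\label{sec:cartan}

Let $\fa$ be a finite-dimensional Euclidean space.

\begin{definition}\label{def:cartan}
A map $\kappa:\Ga_0\to\fa$ is a \emph{Cartan map} if it has the following properties.
\begin{enumerate}
\item[(C1)] The function $\Gc(p,q):=\kappa(p^{-1})+\kappa(q)-\kappa(p^{-1}q)$ extends continuously to $\Omega$.
\item[(C2)] There is a linear form $\ell$ with $\ell(\kappa(g))\ge|g|-C$ for all $g\in\Ga_0$.
\item[(C3)] A dense subgroup of $\fa$ is generated by the \emph{cross-ratios}
$$
\Gc(\xi,\eta)+\Gc(\xi',\eta')-\Gc(\xi,\eta')-\Gc(\xi',\eta),
$$
where $\{\xi,\xi'\}$ and $\{\eta,\eta'\}$ are disjoint subsets of $\partial\Ga_0$.
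\end{enumerate}
\end{definition}

By (C1) and (H1), for every $K$ there is $C_K$ such that
\begin{equation}\label{eq:additive}
(g^{-1}|h)\le K\quad\Longrightarrow\quad\norm{\kappa(gh)-\kappa(g)-\kappa(h)}\le C_K.
\end{equation}
In particular, multiplying by a generator on either side changes $\kappa$ by a bounded amount. Together with (C2), this gives
\begin{equation}\label{eq:qi}
1+\norm{\kappa(g)}\asymp1+|g|.
\end{equation}

\subsection{Displacements}
For $\varphi,p,q\in\Ga_0$, define
$$
\Delta_\varphi(p,q):=\kappa(p^{-1}\varphi q)-\kappa(p^{-1}q).
$$
Expanding in two ways, we get
\begin{equation}\label{eq:two}
\begin{aligned}
\Delta_\varphi(p,q)&=\kappa(\varphi)-\Gc(\varphi^{-1},q)-\Gc(p,\varphi q)+\Gc(p,q)\\
&=\kappa(\varphi)-\Gc(p,\varphi)-\Gc(\varphi^{-1}p,q)+\Gc(p,q).
\end{aligned}
\end{equation}
So under (C1), $\Delta_\varphi$ extends continuously to the open set
$$
\Omega_\varphi:=\{(p,q)\in\Omega:(p,\varphi q)\in\Omega\}.
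$$
Wherever the terms are defined, we have
\begin{equation}\label{eq:cocycle}
\Delta_{\varphi\varphi'}(p,q)=\Delta_\varphi(p,\varphi'q)+\Delta_{\varphi'}(p,q),\qquad
\Delta_{b\varphi b^{-1}}(bp,bq)=\Delta_\varphi(p,q).
\end{equation}
If $\varphi$ has infinite order, with attracting and repelling points $\varphi^\pm$, then $\kappa(\varphi^{n+1})-\kappa(\varphi^n)$ converges. Therefore
\begin{equation}\label{eq:jordan}
\lambda(\varphi):=\lim_{n\to+\infty}\frac{\kappa(\varphi^n)}n
=\Delta_\varphi(\varphi^-,\varphi^+)=\kappa(\varphi)-\Gc(\varphi^{-1},\varphi^+).
\end{equation}

The next lemma says that a single surgery can approximate any vector.

\begin{lemma}\label{lem:dense}
Let $\kappa$ be a Cartan map and $H<\Ga_0$ a full subgroup. The vectors $\Delta_\varphi(\xi,\eta)$, with $\varphi\in H$ and $(\xi,\eta)$ a boundary pair in $\Omega_\varphi$, are dense in $\fa$.
\end{lemma}

\begin{proof}
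Let $S$ be the closure of this set of vectors. Since $\Delta_{\varphi^{-1}}(\xi,\varphi\eta)=-\Delta_\varphi(\xi,\eta)$, we have $S=-S$.

Take two such triples $(\varphi_i,\xi_i,\eta_i)$, $i=1,2$. Choose $b_n\in H$ with $b_n\to\eta_1$ and $b_n^{-1}\to\xi_2$. By (H2), both $b_n\eta_2$ and $b_n\varphi_2\eta_2$ tend to $\eta_1$, and $b_n^{-1}\xi_1\to\xi_2$. For large $n$, \eqref{eq:cocycle} gives
$$
\Delta_{\varphi_1b_n\varphi_2b_n^{-1}}(\xi_1,b_n\eta_2)
=\Delta_{\varphi_1}(\xi_1,b_n\varphi_2\eta_2)+\Delta_{\varphi_2}(b_n^{-1}\xi_1,\eta_2).
$$
The right side tends to $\Delta_{\varphi_1}(\xi_1,\eta_1)+\Delta_{\varphi_2}(\xi_2,\eta_2)$. Thus $S$ is a closed subgroup.

By \eqref{eq:two}, $\Delta_\varphi(\xi,\eta)-\Delta_\varphi(\xi',\eta)$ is the cross-ratio with $\eta'=\varphi\eta$. Since $H\eta$ is dense in $\partial\Ga_0$, the group $S$ contains every cross-ratio. By (C3), $S=\fa$.
\end{proof}

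We will verify (C3) by means of the following lemma.

\begin{lemma}\label{lem:hom}
Suppose that $\kappa$ satisfies (C1), and let $B<\fa$ be the closed subgroup generated by the cross-ratios. There is a homomorphism $\Ga_0\to\fa/B$ that sends each infinite order element $\varphi$ to $\lambda(\varphi)+B$.
\end{lemma}

\begin{proof}
By the two formulas in \eqref{eq:two}, changing one coordinate of a boundary pair $(\xi,\eta)\in\Omega_\varphi$ changes $\Delta_\varphi(\xi,\eta)$ by a cross-ratio. As $\partial\Ga_0$ is infinite, any two boundary pairs in $\Omega_\varphi$ are joined by three such changes. So the class $\Delta_\varphi(\xi,\eta)+B$ depends only on $\varphi$. It is additive in $\varphi$ by \eqref{eq:cocycle}, and it has the stated value by \eqref{eq:jordan}.
\end{proof}

\subsection{Examples}\label{subsec:examples}

\begin{proposition}\label{prop:rankone}
Let $M_0=\Ga_0\backslash X$ be a closed negatively curved manifold, and let $p,q\in X$. Then $\kappa(g):=d(p,gq)$ is a Cartan map with values in $\R$.
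\end{proposition}

\begin{proof}
The orbit map is a quasi-isometry. This gives (C2) and identifies $\partial\Ga_0$ with $\partial X$. We have
$$
\Gc(g,h)=2(gp\,|\,hq)_p+d(gp,q)-d(gp,p),
$$
where the Gromov product is that of $X$. After rescaling, $X$ is $\mathrm{CAT}(-1)$, so Gromov products and Busemann functions extend continuously to the boundary \cite{Bo}. This gives (C1).

Here $\lambda(\varphi)$ is the translation length, so $\lambda(\varphi)=\lambda(\varphi^{-1})$. By Lemma \ref{lem:hom}, $2\lambda(\varphi)\in B$. The geodesic flow of $M_0$ is mixing, so the lengths of closed geodesics generate a dense subgroup of $\R$. Hence $B=\R$.
\end{proof}

The same proof applies to any non-elementary convex cocompact action on a proper $\mathrm{CAT}(-1)$ space with non-arithmetic length spectrum.

Now let $\Gsf$ and $\theta$ be as in the introduction. Write $g=k_g\exp(\mu(g))k_g'$ for a Cartan decomposition. Let $\fa_\theta$ be the common kernel of the simple roots outside $\theta$, with the norm given by the Killing form. Let $\kappa(g)$ be the orthogonal projection of $\mu(g)$ to $\fa_\theta$. A finitely generated subgroup $\Ga_0<\Gsf$ is \emph{$\theta$-Anosov} if $\alpha(\mu(g))\ge c|g|-C$ for all $g\in\Ga_0$ and $\alpha\in\theta$.

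We use three known results.
\begin{itemize}
\item A $\theta$-Anosov group is hyperbolic. There is a continuous map $\zeta:\partial\Ga_0\to\Gsf/\mathsf P_\theta$ that sends distinct points to transverse flags, and $k_g\mathsf P_\theta\to\zeta(\xi)$ as $g\to\xi$ (\cite{KLP}, \cite{BPS}, \cite{GGKW}).
\item For each $\alpha\in\theta$ there is an irreducible proximal representation $\rho_\alpha$ on a Euclidean space with $\log\norm{\rho_\alpha(g)}=\omega_\alpha(\kappa(g))$. Here $\omega_\alpha$ is a positive multiple of the fundamental weight, and these forms are a basis of $\fa_\theta^*$. The ratio of the two largest singular values of $\rho_\alpha(g)$ is $e^{\alpha(\mu(g))}$. A flag determines a line and a hyperplane, and for two transverse flags the line of one is not contained in the hyperplane of the other (\cite{Ti}; see \cite[Section 3]{GGKW}).
\item The Jordan projections of a Zariski dense subgroup generate a dense subgroup of the Cartan subspace \cite{Be}.
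\end{itemize}

\begin{proposition}\label{prop:anosov}
If $\Ga_0<\Gsf$ is Zariski dense and $\theta$-Anosov, then $\kappa:\Ga_0\to\fa_\theta$ is a Cartan map.
\end{proposition}

\begin{proof}
Fix $\alpha\in\theta$ and put $T(g)=\rho_\alpha(g)/\norm{\rho_\alpha(g)}$. Then
$$
\omega_\alpha(\Gc(g,h))=-\log\norm{T(g^{-1})T(h)}.
$$
As $h\to\eta\in\partial\Ga_0$, every limit of $T(h)$ has rank one and norm one, and its image is the line of $\zeta(\eta)$. Let $w$ be a unit vector on this line. As $g\to\xi\in\partial\Ga_0$, every limit of $T(g^{-1})$ has rank one and norm one, and its kernel is the hyperplane of $\zeta(\xi)$. Let $f$ be a unit linear form with this kernel.

The norm $\norm{T(g^{-1})T(h)}$ therefore tends to $|f(w)|$, which is non-zero if $\xi\ne\eta$. If $g$ is fixed, the limit is $\norm{T(g^{-1})w}\ne0$. If $h$ is fixed, it is $\norm{f\circ T(h)}\neq0$. This proves (C1).

Property (C2) holds because $\omega_\alpha\ge c\,\alpha$ on the positive Weyl chamber. Finally, the commutator subgroup of $\Ga_0$ is Zariski dense. By Lemma \ref{lem:hom}, its Jordan projections, projected to $\fa_\theta$, lie in $B$. Hence $B=\fa_\theta$.
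\end{proof}

\section{Growth indicators}\label{sec:growth}

From now on, $\kappa:\Ga_0\to\fa$ is a Cartan map and $\Ga<\Ga_0$ is confined. Set
$$
m_r(x):=\#\{\ga\in\Ga:\norm{\kappa(\ga)-x}\le r\},\qquad m(x):=m_1(x).
$$
The \emph{growth indicator} is
$$
\psi_\Ga(v):=\sup\Big\{\limsup_{n\to\infty}\frac{\log m(x_n)}{t_n}:\ t_n\to+\infty,\ \frac{x_n}{t_n}\to v\Big\},
$$
where $\log0=-\infty$. A ball of radius $t$ is covered by polynomially many unit balls, so this agrees with the definition by cones in \cite{Qu} and \cite{KOW}.

The function $\psi_\Ga$ is homogeneous and upper semicontinuous. It is finite and non-negative on the asymptotic cone $\Lc_\Ga$ of $\kappa(\Ga)$, and equals $-\infty$ elsewhere. By (C2) and \eqref{eq:qi}, $\Lc_\Ga\ne\{0\}$ and $\ell>0$ on $\Lc_\Ga\smallsetminus\{0\}$.

The arguments of this section follow Quint \cite{Qu}. We give them because we need a lower bound in every ball of a fixed radius.

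\begin{lemma}\label{lem:glue}
There are a finite set $F\subset\Ga$ and constants $K,C$ with the following properties.
\begin{enumerate}
\item For all $g,h\in\Ga$, there is $f\in F$ with $(g^{-1}|fh)\le K$ and
$$\norm{\kappa(gfh)-\kappa(g)-\kappa(h)}\le C.$$
\item For all $x,y\in\fa$, there is $z\in\fa$ with $\norm{z-x-y}\le C$ and
$$m(z)\ge C^{-1}m(x)m(y).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Ga$ is full, each $(p,q)\in Z\times Z$ admits $f\in\Ga$ with $(p,fq)\in\Omega$. The same $f$ works on a compact neighborhood of $(p,q)$. So (1) follows from compactness, (H1) and \eqref{eq:additive}.

For (2), apply (1) to the pairs $(g,h)$ counted by $m(x)m(y)$. We claim that $(g,h)\mapsto\ga=gfh$ has bounded multiplicity. The element $g$ is within bounded distance of a vertex of a fixed geodesic $[e,\ga]$. If $g',g''$ are vertices of this geodesic in this order, then \eqref{eq:additive} and (C2) give
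$$
\ell(\kappa(g''))-\ell(\kappa(g'))\ge|g''|-|g'|-C.
$$
Since $\norm{\kappa(g)-x}\le1$, there are boundedly many choices for $g$. Then $f\in F$ determines $h$, and the claim follows.

All the vectors $\kappa(\ga)$ lie in a ball of bounded radius about $x+y$. Cover it by boundedly many unit balls, and take the one that contains the most of them.
\end{proof}

\begin{proposition}\label{prop:growth}
The function $\psi_\Ga$ is concave, and the cone $\Lc_\Ga$ is convex. Moreover, the following hold.
\begin{enumerate}
\item If $\psi\ge\psi_\Ga$ is a linear form and $\eps>0$, then $m(x)\le C_\eps e^{\psi(x)+\eps\norm x}$ for all $x\in\fa$.
\item If $v\in\Lc_\Ga$ and $t_n\to+\infty$, there are $z_n\in\fa$ with $z_n/t_n\to v$ and $t_n^{-1}\log m(z_n)\to\psi_\Ga(v)$.
\item If $v\in\inte\Lc_\Ga$, there is $r\ge1$ such that
$$
\liminf_{n\to\infty}t_n^{-1}\log m_r(x_n)\ge\psi_\Ga(v)
$$
whenever $t_n\to+\infty$ and $x_n/t_n\to v$.
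\end{enumerate}
\end{proposition}

\begin{proof}
If (1) failed along a sequence $x_n\to\infty$, a limit $v$ of $x_n/\norm{x_n}$ would satisfy $\psi_\Ga(v)\ge\psi(v)+\eps$. This is impossible.

For (2), fix $\eps>0$. Choose $s>1/\eps$ and $y\in\fa$ with $\norm{y/s-v}<\eps$ and $\log m(y)\ge(\psi_\Ga(v)-\eps)s$. Let $k=\lfloor t_n/s\rfloor$. Iterating Lemma \ref{lem:glue}(2), we find $z_n$ with
$$
\norm{z_n-ky}\le Ck,\qquad\log m(z_n)\ge k\log m(y)-Ck.
$$
This gives (2) up to errors $O(\eps)$, and a diagonal argument removes them. By (2) and Lemma \ref{lem:glue}(2), $\psi_\Ga(v+w)\ge\psi_\Ga(v)+\psi_\Ga(w)$. This proves concavity and convexity.

For (3), we first show that $\kappa(\Ga)$ comes within bounded distance of every point of some open cone about $v$. Choose a basis $v_1,\dots,v_d\in\Lc_\Ga$ in which $v$ has positive coordinates. Choose long elements $\ga_i\in\Ga$ such that the direction of $\kappa(\ga_i)$ is close to that of $v_i$. Let $\varphi_i=\ga_if_i$, where $f_i\in F$ is given by Lemma \ref{lem:glue}(1) for $g=h=\ga_i$.

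Then $|\varphi_i^2|\ge2|\varphi_i|-C$. By the local-to-global principle for quasi-geodesics, the products $(\varphi_i^{-j}|\varphi_i^k)$, $j,k\ge0$, are bounded independently of the choice of $\ga_i$. By \eqref{eq:additive}, the sequence $\kappa(\varphi_i^k)$ is additive up to a uniformly bounded error, so
$$
\norm{\kappa(\varphi_i^k)-k\lambda(\varphi_i)}\le C\quad\text{for all }k\ge0.
$$
In particular, the direction of $\lambda(\varphi_i)$ is close to that of $v_i$. So $v$ lies in the interior of the cone spanned by the $\lambda(\varphi_i)$. Gluing $\varphi_1^{k_1},\dots,\varphi_d^{k_d}$ by Lemma \ref{lem:glue}(1) proves the assertion.

Now fix $0<\eps<1$, and take $z_n$ from (2) for the sequence $(1-\eps)t_n$. Then $(x_n-z_n)/t_n\to\eps v$. So for large $n$ there is $y_n$ with $m(y_n)\ge1$ at bounded distance from $x_n-z_n$. Lemma \ref{lem:glue}(2) gives $m_r(x_n)\ge C^{-1}m(z_n)$, with $r$ depending only on $v$. Letting $\eps\to0$ proves (3).
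\end{proof}

\section{Surgery graphs}\label{sec:surgery}

Throughout this section we fix a linear form $\psi\ge\psi_\Ga$.

\begin{definition}
A set $E\subset\Ga$ is \emph{negligible} if there are $c,C>0$ such that
$$
\#\{\ga\in E:\norm{\kappa(\ga)-x}\le1\}\le Ce^{\psi(x)-c\norm x}\quad\text{for all }x\in\fa.
$$
\end{definition}

Finite sets are negligible, and so are finite unions of negligible sets.

\subsection{Weights and moves}
The group $\Ga_0$ acts on $\Hc\times Z\times Z$ by $a\cdot(H,p,q)=(aHa^{-1},ap,aq)$. A \emph{weight} is a continuous function $\chi\ge0$ on this space that has compact support in $\Hc\times\Omega$ and is Lipschitz in $(p,q)$, uniformly in $H$. For $\ga\in\Ga$, set
$$
D_\chi(\ga):=\sum_{g\in\Ga_0}\chi\big(g^{-1}\cdot(\Ga,e,\ga)\big).
$$

A \emph{move} is a pair $(\varphi,\chi)$, where $\varphi\in\Ga_0$ and $\chi$ is a weight with support in $\{H\in\Hc:\varphi\in H\}\times\Omega_\varphi$. By (H3), the function
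$$
\chi^\varphi(H,p,q):=\chi(H,p,\varphi^{-1}q)
$$
is then a weight as well.

A move defines weighted directed edges on $\Ga$. For each $\ga\in\Ga$ and $g\in\Ga_0$ with $w:=\chi(g^{-1}\cdot(\Ga,e,\ga))>0$, we draw an edge of weight $w$ from $\ga$ to
$$
\ga':=g\varphi g^{-1}\ga.
$$
Since $\varphi\in g^{-1}\Ga g$, we have $\ga'\in\Ga$. Moreover,
\begin{equation}\label{eq:edge}
\kappa(\ga')-\kappa(\ga)=\Delta_\varphi(g^{-1},g^{-1}\ga).
\end{equation}

A \emph{surgery graph} consists of the edges of finitely many moves $(\varphi_i,\chi_i)$, counted with multiplicity. Its weighted out-degree and in-degree are
$$
D^+=\sum_iD_{\chi_i},\qquad D^-=\sum_iD_{\chi_i^{\varphi_i}}.
$$

\begin{lemma}\label{lem:stable}
In a surgery graph, $D^\pm(\ga)\le C(1+|\ga|)$. Each of $|\cdot|$, $\kappa$, $D^+$ and $D^-$ changes by a bounded amount along an edge.
\end{lemma}

\begin{proof}
Let $\chi$ be any weight. For $H\in\Hc$ and $p,q\in\Ga_0$, put
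$$
D(H,p,q):=\sum_{a\in\Ga_0}\chi\big(a^{-1}\cdot(H,p,q)\big).
$$
This function is $\Ga_0$-invariant. By (H1), only those $a$ within bounded distance of $[p,q]$ contribute. This gives the linear bound. We claim that
\begin{equation}\label{eq:Dadd}
(p|q)\le K\quad\Longrightarrow\quad|D(H,p,q)-D(H,p,e)-D(H,e,q)|\le C_K.
\end{equation}

Every $a$ that contributes to one of the three sums is within bounded distance of $[p,e]\cup[e,q]$. There are boundedly many such $a$ of each length. Suppose that $a$ is near $[e,q]$. Then $|p^{-1}a|\ge|p|+|a|-C$, so $(a^{-1}p\,|\,a^{-1})\ge|a|-C$. By (H3), the terms indexed by $a$ in $D(H,p,q)$ and $D(H,e,q)$ differ by at most $Ce^{-c|a|}$. By (H1), the term in $D(H,p,e)$ vanishes once $|a|$ is large. The case where $a$ is near $[p,e]$ is symmetric. Summing over $a$ proves \eqref{eq:Dadd}.

Now consider an edge from $\ga$ to $\ga'=g\varphi g^{-1}\ga$, and write $(H,p,q)=g^{-1}\cdot(\Ga,e,\ga)$. The products $(p|q)$ and $(p|\varphi q)$ are bounded, and $(\varphi^{-1}|q)\le|\varphi|$. Since $\varphi\in H$, invariance gives $D(H,e,\varphi q)=D(H,\varphi^{-1},q)$. Using \eqref{eq:Dadd} three times, we obtain
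\begin{align*}
D_\chi(\ga')=D(H,p,\varphi q)&=D(H,p,e)+D(H,\varphi^{-1},q)+O(1)\\
&=D(H,p,e)+D(H,e,q)+O(1)=D_\chi(\ga)+O(1).
\end{align*}
Both $|\ga|$ and $|\ga'|$ equal $|p|+|q|+O(1)$. The assertion on $\kappa$ follows from \eqref{eq:edge}, as $\Delta_\varphi$ is bounded on the support of the move.
\end{proof}

\subsection{The degree estimate}

\begin{lemma}\label{lem:expansion}
Consider a surgery graph, or a surgery graph with all edges reversed. Let $D^+$ and $D^-$ be its out-degree and in-degree. Let $s\in\R$ be such that
$$
\psi(\kappa(\ga'))-\psi(\kappa(\ga))\le s\quad\text{for every edge }\ga\to\ga'.
$$
Then for every $\eta>0$, the set
$$
E:=\{\ga\in\Ga:D^+(\ga)>e^sD^-(\ga)+\eta|\ga|\}
$$
is negligible.
\end{lemma}

\begin{proof}
Let $x\in\fa$ with $t:=\norm x$ large, and let $E_x=\{\ga\in E:\norm{\kappa(\ga)-x}\le1\}$. By \eqref{eq:qi}, $|\ga|\asymp t$ on $E_x$.

By Lemma \ref{lem:stable}, there are $\beta,\eta',C_1>0$, independent of $x$, with the following property. Let $k=\lfloor\beta t\rfloor$. If $\ga$ can be reached from $E_x$ in at most $k$ steps, then
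$$
D^+(\ga)\ge e^sD^-(\ga)+2\eta't,\qquad D^-(\ga)\le C_1t.
$$
In particular $D^+(\ga)>0$. Let $\ga\to\ga'$ be an edge on a path of length at most $k$ from $E_x$. Since $t$ is large and $D^-(\ga')-D^-(\ga)$ is bounded,
\begin{equation}\label{eq:gain}
D^+(\ga)\ge e^sD^-(\ga')+\eta't\ge e^{s+b}D^-(\ga'),
\end{equation}
where $b>0$ is defined by $e^{s+b}=e^s+\eta'/C_1$.

Consider all paths $\ga_0\to\dots\to\ga_k$ with $\ga_0\in E_x$, and write $w_1,\dots,w_k$ for their edge weights. Let $E'$ be the set of their endpoints. Then
$$
\#E_x=\sum_{\text{paths}}\prod_{j=1}^k\frac{w_j}{D^+(\ga_{j-1})}
\le e^{-(s+b)k}\sum_{\text{paths}}\prod_{j=1}^k\frac{w_j}{D^-(\ga_j)}
\le e^{-(s+b)k}\,\#E'.
$$
The first product is the probability of the path for the forward random walk from $\ga_0$, which explains the equality. The middle step is \eqref{eq:gain}. The second product is the probability of the path for the backward walk from $\ga_k$, which explains the last inequality.

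Every $\ga\in E'$ satisfies $\norm{\kappa(\ga)}\le Ct$ and $\psi(\kappa(\ga))\le\psi(x)+sk+\norm\psi$. This region of $\fa$ is covered by polynomially many unit balls centered in it. By Proposition \ref{prop:growth}(1), for every $\eps>0$,
$$
\#E'\le C_\eps e^{\psi(x)+sk+\eps t}.
$$
Taking $\eps=b\beta/2$ gives $\#E_x\le Ce^{\psi(x)-b\beta t/2}$.
\end{proof}

\subsection{A pattern theorem}

\begin{proposition}\label{prop:pattern}
Let $\chi$ be a weight. Suppose that for each $H\in\Hc$ there is a boundary pair $(\xi,\eta)$ with $\chi(H,\xi,\eta)>0$. Then there is $c_0>0$ such that
$$
\{\ga\in\Ga:D_\chi(\ga)<c_0|\ga|\}
$$
is negligible.
\end{proposition}

\begin{proof}
Let $\Omega_0$ be the closure of $\{(p,q)\in\Ga_0\times\Ga_0:(p|q)=0\}$. It is a compact subset of $\Omega$.

Fix $(H,p,q)\in\Hc\times\Omega_0$, and choose a boundary pair with $\chi(H,\xi,\eta)>0$. By Lemma \ref{lem:full}, $H$ is full. So we can choose $a\in H$ with $a^{-1}p$ close to $\xi$, and then $\varphi\in H$ with $a^{-1}\varphi q$ close to $\eta$. As $a^{-1}Ha=H$, this gives
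$$
\chi\big(a^{-1}\cdot(H,p,\varphi q)\big)>0.
$$
In particular $(p,q)\in\Omega_\varphi$. With $a$ and $\varphi$ fixed, the left side is bounded below by a positive constant near $(H,p,q)$.

Let $\chi'$ be the product of the indicator function of a small clopen neighborhood of $H$ and a Lipschitz bump function at $(p,q)$ with small support. We obtain a move $(\varphi,\chi')$ such that $\chi'=1$ near $(H,p,q)$ and
$$
(\chi')^\varphi(z)\le C\chi(a^{-1}\cdot z)\quad\text{for all }z\in\Hc\times Z\times Z.
$$
Summing along an orbit gives $D_{(\chi')^\varphi}\le CD_\chi$.

By compactness, there are finitely many such moves $(\varphi_i,\chi_i)$ with $\sum_i\chi_i\ge1$ on $\Hc\times\Omega_0$. Each vertex $g$ of a geodesic $[e,\ga]$ satisfies $(g^{-1},g^{-1}\ga)\in\Omega_0$. So in the resulting surgery graph,
$$
D^+(\ga)\ge|\ga|,\qquad D^-(\ga)\le CD_\chi(\ga).
$$
By Lemma \ref{lem:stable}, the hypothesis of Lemma \ref{lem:expansion} holds for some $s$. Hence $|\ga|\le Ce^sD_\chi(\ga)+|\ga|/2$ outside a negligible set.
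\end{proof}

\subsection{Transport by a prescribed vector}

\begin{theorem}\label{thm:transport}
Let $u\in\fa$ and $\eps>0$. There are a negligible set $E$ and a function $P:(\Ga\smallsetminus E)\times\Ga\to[0,1]$ with the following properties.
\begin{enumerate}
\item $\sum_{\ga'}P(\ga,\ga')=1$ for every $\ga\in\Ga\smallsetminus E$.
\item $\sum_{\ga}P(\ga,\ga')\le e^{-\psi(u)+\eps}$ for every $\ga'\in\Ga$.
\item If $P(\ga,\ga')>0$, then
$$
\norm{\kappa(\ga')-\kappa(\ga)-u}<\eps,\qquad\varrho(\ga,\ga')<\eps,\qquad\varrho(\ga^{-1},\ga'^{-1})<\eps.
$$
\end{enumerate}
In particular, for every bounded set $A\subset\fa$, with $\eps$-neighborhood $A_\eps$,
\begin{equation}\label{eq:transport}
\#\{\ga\in\Ga\smallsetminus E:\kappa(\ga)\in A\}\le e^{-\psi(u)+\eps}\,\#\{\ga\in\Ga:\kappa(\ga)\in u+A_\eps\}.
\end{equation}
\end{theorem}

\begin{proof}
Choose $0<\eps_1<\eps$ with $\norm\psi\eps_1<\eps$, and put $s=-\psi(u)+\norm\psi\eps_1$.

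Let $H\in\Hc$. By Lemmas \ref{lem:full} and \ref{lem:dense}, there is $\varphi\in H$ such that the open set
$$
\{(p,q)\in\Omega_\varphi:\norm{\Delta_\varphi(p,q)-u}<\eps_1\}
$$
contains a boundary pair. Take a non-negative Lipschitz function that has compact support in this set and is positive at that pair. Its product with the indicator function of the clopen set $\{H'\in\Hc:\varphi\in H'\}$ defines a move.

Finitely many of these clopen sets cover $\Hc$. Consider the surgery graph of the corresponding moves $(\varphi_i,\chi_i)$. By \eqref{eq:edge}, each edge changes $\kappa$ by a vector within $\eps_1$ of $u$.

Proposition \ref{prop:pattern} applies to $\sum_i\chi_i$. So $D^+(\ga)\ge c_0|\ga|$ outside a negligible set. Choose $\eta>0$ with $e^s+\eta/c_0<e^{-\psi(u)+\eps}$, and apply Lemma \ref{lem:expansion} to the reversed graph. We find a negligible set $E$ outside which
\begin{equation}\label{eq:typical}
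D^+(\ga)\ge c_0|\ga|,\qquad D^-(\ga)\le(e^s+\eta/c_0)D^+(\ga).
\end{equation}

Write an edge as $\ga=gh\to\ga'=g\varphi_ih$. The point $g$ is within bounded distance of both $[e,\ga]$ and $[e,\ga']$. Likewise, $h^{-1}$ is within bounded distance of both $[e,\ga^{-1}]$ and $[e,\ga'^{-1}]$. By (H3), there is $n_0$ such that the last two inequalities in (3) hold whenever $|g|,|h|\ge n_0$.

Delete all other edges, and let $D'$ be the remaining out-degree. Then $D'\ge D^+-C$. By \eqref{eq:typical} and Lemma \ref{lem:stable}, after adding a finite set to $E$ we have $D'(\ga)>0$ and
\begin{equation}\label{eq:compare}
D^-(\ga')\le e^{-\psi(u)+\eps}D'(\ga)
\end{equation}
for every $\ga\notin E$ and every edge $\ga\to\ga'$.

Let $W(\ga,\ga')$ be the total weight of the remaining edges from $\ga$ to $\ga'$, and set $P(\ga,\ga')=W(\ga,\ga')/D'(\ga)$. Properties (1) and (3) hold by construction. Property (2) follows from \eqref{eq:compare}, since $\sum_\ga W(\ga,\ga')\le D^-(\ga')$.
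\end{proof}

\section{Ratio limit theorems}\label{sec:ratio}

\subsection{Local limits of the orbit}

\begin{theorem}\label{thm:local}
Let $\psi\ge\psi_\Ga$ be a linear form. Let $x_n\to\infty$ in $\fa$ and $r\ge1$ satisfy
\begin{equation}\label{eq:lower}
m_r(x_n)\ge e^{\psi(x_n)-o(\norm{x_n})}.
\end{equation}
Put $z_n(\ga):=(\ga^{-1},\ga,\kappa(\ga)-x_n)\in Z\times Z\times\fa$. Then the measures
$$
\nu_n:=\frac1{m_r(x_n)}\sum_{\ga\in\Ga}\mathrm{Dirac}_{z_n(\ga)}
$$
form a vaguely precompact sequence. Every limit has the form $\sigma\otimes e^{\psi(u)}du$, where $\sigma$ is a non-zero finite measure on $\partial\Ga_0\times\partial\Ga_0$.
\end{theorem}

\begin{proof}
By \eqref{eq:lower}, a negligible set contributes $o(1)$ to the $\nu_n$-mass of any compact set.

Let $y\in\fa$. Apply \eqref{eq:transport} with $u=-y$ and $\eps=1/2$, taking for $A$ the ball of radius $1/2$ about $x_n+y$. This gives
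$$
\nu_n\big(Z\times Z\times B(y,1/2)\big)\le e^{\psi(y)+1/2}+o(1).
$$
So the sequence is precompact. Let $\nu$ be a limit. It gives mass at least one to $Z\times Z\times\overline{B(0,r)}$. It is carried by $\partial\Ga_0\times\partial\Ga_0\times\fa$, because $x_n\to\infty$.

Let $f\ge0$ be continuous with compact support, let $u\in\fa$, and set $f_u(p,q,y)=f(p,q,y-u)$. For $0<\eps<1$, take $P$ from Theorem \ref{thm:transport}. If $P(\ga,\ga')>0$, uniform continuity gives
$$
f(z_n(\ga))\le f_u(z_n(\ga'))+\tau(\eps)\mathbf 1_Q(z_n(\ga')).
$$
Here $Q$ is a compact set independent of $\eps$ and $n$, and $\tau(\eps)\to0$ as $\eps\to0$. Multiplying by $P(\ga,\ga')$ and summing, we get
$$
\nu_n(f)\le e^{-\psi(u)+\eps}\big(\nu_n(f_u)+\tau(\eps)\nu_n(Q)\big)+o(1).
$$
Let $n\to\infty$ and then $\eps\to0$. We obtain $\nu(f_u)\ge e^{\psi(u)}\nu(f)$. The same inequality for $f_u$ and $-u$ shows that equality holds.

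Thus $e^{-\psi}\nu$ is invariant under all translations of $\fa$. It is therefore the product of a finite measure $\sigma$ with Lebesgue measure.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

\emph{Part (1).} Let $v\in\Lc_\Ga\smallsetminus\{0\}$, and let $x_n$ be the sequence given by Proposition \ref{prop:growth}(2) for $t_n=n$. It satisfies \eqref{eq:lower}, with $r=1$, for \emph{every} form $\psi$ tangent at $v$. The measures $\nu_n$ do not depend on $\psi$, and any of their limits determines $\psi$ by Theorem \ref{thm:local}. Hence
\begin{equation}\label{eq:unique}
\text{at most one linear form is tangent to $\psi_\Ga$ at $v$.}
\end{equation}

If $v\in\partial\Lc_\Ga$, there is a non-zero linear form $\psi'$ with $\psi'\ge0$ on $\Lc_\Ga$ and $\psi'(v)=0$. If $\psi$ were tangent at $v$, then $\psi+\psi'$ would be tangent too, contrary to \eqref{eq:unique}.

By concavity and homogeneity, a tangent form exists at every point of the relative interior of $\Lc_\Ga$. These points are non-zero, so they do not lie in $\partial\Lc_\Ga$. Thus $\inte\Lc_\Ga\ne\emptyset$. Tangent forms are exactly the supergradients of $\psi_\Ga$. A concave function with a unique supergradient at each point of an open set is $C^1$ there.

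\medskip
\emph{Part (2).} Let $x_n\to\infty$ with $x_n/\norm{x_n}\to v$. By Proposition \ref{prop:growth}(3), \eqref{eq:lower} holds for some $r$. By Theorem \ref{thm:local}, every subsequence has a further subsequence along which the projections of $\nu_n$ to $\fa$ converge to a positive multiple of $e^{\psi(u)}du$. The multiple cancels in the ratio.

\medskip
\emph{Part (3).} Let $v$ be a unit vector that maximizes $\psi_\Ga$, and let $\delta=\psi_\Ga(v)$. For $w\in\Lc_\Ga$ and $s>0$,
$$
\delta+s\psi_\Ga(w)\le\psi_\Ga(v+sw)\le\delta\norm{v+sw}.
$$
Letting $s\to0$ shows that $\psi:=\delta\langle v,\cdot\rangle$ satisfies $\psi\ge\psi_\Ga$. By Proposition \ref{prop:growth}(1) and (2), $N(R)=e^{\delta R+o(R)}$. We have $\delta>0$, since $\Ga$ contains a non-abelian free group.

Fix $s\in\R$ and $0<\eps<1$. Take $E$ from Theorem \ref{thm:transport} for $u=sv$, and set
$$
A=\{x\in\fa:\norm x\le R,\ \langle v,x\rangle\ge(1-\eps)R\}.
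$$
Among the elements counted by $N(R)$, those in $E$ form an exponentially small proportion. By Proposition \ref{prop:growth}(1), so do those with $\kappa(\ga)\notin A$. For $x\in A$,
$$
\norm{x+sv}^2\le R^2+2sR+2\eps|s|R+s^2,
$$
and hence $\norm{x+sv}\le R+s+\eps|s|+o(1)$. Now \eqref{eq:transport} gives
$$
(1-o(1))N(R)\le e^{-\delta s+\eps}N\big(R+s+\eps(|s|+2)\big).
$$
Given $t\in\R$, take $s<t$, let $\eps\to0$, and then let $s\to t$. This yields
$$
\liminf_{R\to+\infty}\frac{N(R+t)}{N(R)}\ge e^{\delta t}.
$$
The same inequality for $-t$ gives the matching upper bound. \qed

\subsection{Closed geodesics}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Changing the base points changes $N(T)$ by at most a bounded factor, by Theorem \ref{thm:general}(3). So we may take $\kappa(g)=d(o,go)$ for some $o\in X$. The group $\Ga_0$ is torsion-free, so $\Ga$ is infinite and hence confined. By Proposition \ref{prop:growth}(3), there is $r$ such that Theorem \ref{thm:local} applies with $\psi(u)=\delta u$ to every sequence $T_n\to+\infty$. Pass to a subsequence along which $\nu_n\to\sigma\otimes e^{\delta u}du$.

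We first note that $\sigma$ has full support. For $a\in\Ga$, the bijection $\ga\mapsto a\ga$ changes $\kappa$ by a bounded amount, and $\varrho((a\ga)^{-1},\ga^{-1})\to0$ as $\ga\to\infty$. So the support of $\sigma$ is invariant under $\Ga$ acting on the second coordinate. The map $\ga\mapsto\ga a$ gives the same for the first coordinate. Since $\Ga$ is full, the support is $\partial\Ga_0\times\partial\Ga_0$.

Choose a compactly supported continuous function $\rho\ge0$ on $X$ with $\sum_{g\in\Ga_0}\rho(gz)=1$ for all $z\in X$. For a boundary pair $(\xi,\eta)$, let $h(\xi,\eta)$ be the integral of $\rho$ along the geodesic from $\xi$ to $\eta$. Extend $h$ to a continuous function with compact support in $\Omega$.

For a non-trivial conjugacy class $\mathfrak c$ of $\Ga_0$, let $\lambda(\mathfrak c)$ be its length, and let $\lambda_0(\mathfrak c)$ be the length of the underlying primitive geodesic. Unfolding gives $\sum_{\ga\in\mathfrak c}h(\ga^-,\ga^+)=\lambda_0(\mathfrak c)$. So for $f\in C_c(\R)$,
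$$
S_f(T):=\sum_{\mathfrak c\subset\Ga\smallsetminus\{e\}}\lambda_0(\mathfrak c)f(\lambda(\mathfrak c)-T)
=\sum_{\ga\in\Ga\smallsetminus\{e\}}h(\ga^-,\ga^+)f(\lambda(\ga)-T).
$$

By (H2), $\varrho(\ga,\ga^+)\to0$ and $\varrho(\ga^{-1},\ga^-)\to0$ as $\ga\to\infty$. By \eqref{eq:jordan}, as long as $(\ga^{-1},\ga)$ stays in a compact subset of $\Omega$,
$$
\lambda(\ga)=\kappa(\ga)-\Gc(\ga^{-1},\ga)+o(1).
$$
Put $\Phi(p,q,y)=h(p,q)f(y-\Gc(p,q))$, a continuous function with compact support. The term indexed by $\ga$ in $S_f(T_n)$ differs from $\Phi(z_n(\ga))$ by a uniform $o(1)$, and both vanish unless $\kappa(\ga)-T_n$ lies in a fixed bounded set. Therefore
\begin{equation}\label{eq:geod}
\frac{S_f(T_n)}{m_r(T_n)}\longrightarrow c_\sigma\int f(u)e^{\delta u}\,du,
\qquad c_\sigma:=\int h\,e^{\delta\Gc}\,d\sigma\in(0,\infty).
\end{equation}

Let $\delta_0$ be the critical exponent of $\Ga_0$. Non-primitive classes contribute $O(Te^{\delta_0T/2})$ to $S_f(T)$. Arzhantseva--Cashen proved that $\delta>\delta_0/2$ for every infinite normal subgroup of a group acting properly, with a strongly contracting element and with purely exponential growth \cite{AC}. This applies to $\Ga_0$. Since $m_r(T)\ge e^{\delta T-o(T)}$, we may discard the non-primitive classes in \eqref{eq:geod}. The remaining classes have $\lambda_0(\mathfrak c)=T_n+O(1)$.

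Put $w(T)=\pi(T)-\pi(T-1)$. Approximating the indicator function of $(t-1,t]$ by continuous functions, we find
$$
\frac{T_n\,w(T_n+t)}{m_r(T_n)}\longrightarrow c_\sigma\int_{t-1}^te^{\delta u}\,du
\quad\text{for every }t\in\R.
$$
Every sequence $T_n\to+\infty$ has a subsequence of this kind. Hence
$$
\frac{w(T+t)}{w(T)}\to e^{\delta t}\qquad\text{and}\qquad w(T)\asymp\frac{m_r(T)}T.
$$
Since $\pi(T)=\sum_{j\ge0}w(T-j)$ and $\delta>0$, it follows that $\pi(T)/w(T)\to(1-e^{-\delta})^{-1}$. This proves the ratio limit for $\pi$. Finally, $m_r(T)\asymp N(T)$ by Theorem \ref{thm:general}(3).
\end{proof}

\subsection{The remaining statements of the introduction}

\begin{proof}[Proof of Theorem \ref{thm:arcs}]
Suppose that the injectivity radius of $M$ is at most $r_0$, and fix $o\in X$. Then every conjugate of $\Ga$ meets the finite set
$$
\{g\in\Ga_0\smallsetminus\{e\}:d(o,go)\le2r_0\}.
$$
So does every limit of conjugates. As $\Ga_0$ is torsion-free, $\Ga$ is confined. Now apply Proposition \ref{prop:rankone} and Theorem \ref{thm:general}(3).
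\end{proof}

Theorem \ref{thm:anosov} follows from Proposition \ref{prop:anosov} and Theorem \ref{thm:general}.

\begin{proof}[Proof of Corollary \ref{cor:rigidity}]
By Proposition \ref{prop:growth}(1) and (2), every linear form $\psi$ that is positive on $\Lc_\Ga\smallsetminus\{0\}$ satisfies
$$
\delta_\psi(\Ga)=\max_{v\in\Lc_\Ga\smallsetminus\{0\}}\frac{\psi_\Ga(v)}{\psi(v)}.
$$
Thus $\psi_1,\psi_2\ge\psi_\Ga$, and $\psi=t\psi_1+(1-t)\psi_2$ has $\delta_\psi(\Ga)\le1$. If equality held, then $\psi(v)=\psi_\Ga(v)$ for some $v\in\Lc_\Ga\smallsetminus\{0\}$. Both $\psi_1$ and $\psi_2$ would be tangent at $v$, contrary to \eqref{eq:unique}.
\end{proof}

\end{document}
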